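\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Co}{Corollary}[section]
\newtheorem{Lm}{Lemma}[section]
\newtheorem{Dfi}{Definition}[section]
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbf{G}}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\p}{\partial}
\newcommand{\Os}{O^\ast}
\newcommand{\Res}{\operatorname{Res}}

\begin{document}
\title{Infinitely Many Free Boundary Minimal Discs in Convex Bodies.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract :} {\it We prove that, for an open and dense set of smooth strictly convex bodies of $\R^3$, there are infinitely many geometrically distinct immersed minimal discs meeting the boundary orthogonally. The same holds for surfaces of genus zero with any prescribed number of boundary components. This set contains every ellipsoid with a unique longest axis, however close to the ball, although the ball itself contains only flat discs. The result follows from a local theorem valid in arbitrary codimension: in a strictly convex body, every non-degenerate embedded free boundary minimal disc is a Hausdorff limit of other free boundary minimal discs. These are made of one copy of the given disc to which a large number of further copies are attached, each by a single half-catenoid.}

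\medskip

\noindent{\bf Math. Class. 53A10, 49Q05, 58E12, 58E20}

\section{Introduction}

The free boundary version of the Plateau problem goes back to Courant \cite{Co}. It asks for minimal surfaces in a domain $\Om\subset\R^n$ which meet $\p\Om$ orthogonally. When $\Om$ is strictly convex all such surfaces are unstable, so they cannot be found by minimization. The first existence results for general convex bodies are min-max theorems. Struwe \cite{St} obtained a possibly branched disc, Gr\"uter and Jost \cite{GJ} an embedded one in $\R^3$, and Fraser \cite{Fr} a disc of low index in any dimension.

The viscosity method of Rivi\`ere \cite{Ri}, completed in \cite{PR} and extended to free boundaries by Pigati \cite{Pi}, turned such statements into a general principle. Every non-trivial min-max problem for the area among immersions of a fixed surface is solved by branched minimal surfaces of no greater topological complexity. This principle does not say how many \underbar{different} surfaces of a given type exist, since different min-max problems may return the same surfaces with different multiplicities.

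For general convex bodies of $\R^3$ the results known to us are of two kinds. With no control on the topology, there are infinitely many free boundary minimal surfaces \cite{GLWZ}, \cite{Wa}. This is the analogue of Yau's conjecture \cite{Ya}, proved for closed manifolds by Song \cite{So}. With prescribed topology, finitely many surfaces have been found. Haslhofer and Ketover \cite{HK} obtained two embedded discs, and three generically. Maximo, Nunes and Smith \cite{MNS} obtained an annulus, and Ko and Shao \cite{KS} three annuli. Sufficiently elongated ellipsoids contain non-planar discs \cite{Pe}, \cite{HK}. On the other hand Nitsche \cite{Ni} proved that every free boundary minimal disc in the round ball is flat. One could thus expect a nearly round ellipsoid with distinct axes to contain only its three planar discs.

The purpose of this work is to show that the generic convex body contains infinitely many minimal discs. In the sequel a {\it convex body} is a bounded smooth domain $\Om$ whose boundary has positive definite second fundamental form ${\mathbb I}_{\p\Om}$. We write $D$ for the closed unit disc.

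\begin{Dfi}
A {\bf free boundary minimal surface} in $\Om$ is a conformal harmonic immersion $X$ of a compact connected surface $\Sigma$ such that $X(\p\Sigma)\subset\p\Om$ and $\p_\nu X\perp\p\Om$. It is {\bf prime} if it does not factor through a covering of degree at least two. A free boundary minimal disc $u$ is {\bf non-degenerate} if the second variation of the area
\[
Q(f,f):=\int_D|\nabla^\perp f|^2-|\langle{\mathbb I}_u,f\rangle|^2-\int_{\p D}{\mathbb I}_{\p\Om}(f,f)\quad,
\]
defined on normal fields $f$, has trivial null space.\hfill$\Box$
\end{Dfi}

Our main result is the following.

\begin{Th}\label{th-main}
There is a set of convex bodies of $\R^3$, open and dense for the $C^\infty$ topology, with the following property. For each $\Om$ in this set and each $q\ge1$, there are infinitely many prime free boundary minimal surfaces in $\Om$, with pairwise distinct images, of genus zero and with exactly $q$ boundary components. In particular $\Om$ contains infinitely many immersed free boundary minimal discs.\hfill$\Box$
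\end{Th}

It is deduced from a local statement which holds in any codimension.

\begin{Th}\label{th-local}
Let $\Om\subset\R^n$ be a convex body, $n\ge3$, and let $u$ be a non-degenerate embedded free boundary minimal disc in $\Om$, of area $A$. Let $q\ge1$. There are constants $c,C>0$ such that, for every large integer $m$, $\Om$ contains a prime free boundary minimal surface $X_m$ of genus zero with $q$ boundary components satisfying
\be\label{area}
e^{-C\,m\log m}\le(m+1)\,A-\mbox{Area}(X_m)\le e^{-c\,m}\quad.
\ee
The image of $X_m$ is different from $u(D)$ and converges to $u(D)$ in Hausdorff distance. The varifold of $X_m$, divided by $m+1$, converges to that of $u$.\hfill$\Box$
\end{Th}

\begin{Co}\label{co-ell}
Let $a_1>a_2\ge a_3>0$. The ellipsoid $\{\sum x_i^2/a_i^2<1\}\subset\R^3$ contains infinitely many geometrically distinct non-planar immersed free boundary minimal discs.\hfill$\Box$
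\end{Co}

Nitsche's theorem is therefore destroyed by arbitrarily small quadratic perturbations of the ball. It also shows that the non-degeneracy assumption cannot be removed from theorem~\ref{th-local}. Nor can ``immersed'' be replaced by ``embedded'' in theorem~\ref{th-main}. Indeed, by the compactness theorem of Fraser and Li \cite{FL}, a convex body whose embedded discs are all non-degenerate contains only finitely many of them. In the language of \cite{DR}, the boundary values of our discs are infinitely many $1/2-$harmonic maps from $S^1$ into $\p\Om$ with distinct images.

Our method falls short of treating all convex bodies.

\medskip

{\bf Open problem}: Does every convex body of $\R^3$ contain infinitely many free boundary minimal discs? What remains is the case where there are finitely many embedded discs and all of them are degenerate.

\medskip

The proof does not use min-max among immersions, and goes as follows. We take one copy of $u$, the {\it centre}, and $m$ copies with the opposite orientation, the {\it leaves}. Each leaf is joined to the centre by a half-catenoid placed on $\p\Om$. The result is a disc because the graph of the connections is a tree; $q-1$ additional necks on the last leaf create the other boundary components. A neck of size $\ep$ acts as a spring of stiffness $1/\log\ep^{-1}$. A single spring cannot hold the centre against its instability, but $m$ of them can when $\log\ep^{-1}$ is of order $m$.

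The positions and the fluxes of the necks are governed by a Coulomb energy on $\p D$, which we maximize in proposition~\ref{pr-coulomb}. In section III we reduce the exact problem to finite dimension. The errors are exponentially small in $m$, so every polynomial loss is harmless. The reduced energy has a saddle structure, and a retraction argument provides a critical point without any non-degeneracy of the Coulomb maximizer.

Several ingredients are borrowed. Describing sheets by Green functions with poles at the necks is Kapouleas' linearized doubling \cite{Ka}, \cite{KM}. Half-catenoids along the boundary were used in the ball by Folha, Pacard and Zolotareva \cite{FPZ}; their surfaces have two sheets, and each neck adds a boundary component. The closest work is that of Chu and Stern \cite{CS}. They double closed index one minimal surfaces in generic three-manifolds, with genus tending to infinity, by extremizing a projectivized Coulomb energy. Our function $F$ is the counterpart of theirs. The comparison of the second variations of area and energy is that of Ejiri and Micallef \cite{EM}. The finite dimensional reduction near bubbles follows a classical pattern (see \cite{Ba}, \cite{MRS}), and the retraction argument is Wa\.zewski's \cite{Wz}.

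\section{The interaction energy of the necks.}

Until section IV we fix $\Om$, $u$ and $q$ as in theorem~\ref{th-local}. The constants $c,C>0$ depend only on these data, and $m$ is always large.

\subsection{The second variation of the Dirichlet energy.}

The disc $u(D)$ is embedded, transverse to $\p\Om$, and has trivial normal bundle. Hence a neighborhood of it is diffeomorphic to a neighborhood of a hemisphere of $\R^n$, with $\p\Om$ corresponding to the hyperplane $\Pi:=\{x^n=0\}$. In these coordinates the Euclidean metric becomes a metric $G$, and we can arrange that $\p_{x^n}$ is $G-$orthogonal to $\Pi$ along $\Pi$. We work in these coordinates.

A map or a field is {\it admissible} if it takes its values in $\Pi$ along the boundary. The Dirichlet energy is $E(X):=\frac12\int|dX|^2_{G(X)}$. Its first variation is a {\it load}: a pair made of a covector valued density in the interior and a $\Pi^\ast-$valued density on the boundary, acting on admissible fields by integration. We denote by $JV$ the load $\delta^2E_u(V,\cdot)$. The operator $J$ is symmetric and elliptic. Its principal part is the Laplacian, with Neumann condition for the components in $\Pi$ and Dirichlet condition for the last one. Let $g_u:=u^\ast G$, and let $\mathfrak m$ be the three dimensional space of M\"obius vector fields of $D$.

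\begin{Lm}\label{lm-second}{\bf[Kernel and Boundary Instability]}
The kernel of $J$ is $du(\mathfrak m)$. Moreover there exist an admissible field $V$ and a smooth section $\xi$ of the normal bundle of $u$ over $\p D$ such that
\[
\delta^2E_u(V,\cdot)=\int_{\p D}\langle\xi,\cdot\rangle\qquad\mbox{and}\qquad\delta^2E_u(V,V)<0\quad.
\]
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-second}.} An admissible field can be written $V=f+du(\sigma)$, with $f$ normal and $\sigma$ tangent to $\p D$ along $\p D$. The integrand of $E-\mbox{Area}$ is half the square of the difference of the singular values of $dX$. Hence
\[
\delta^2E_u(V,V)=Q(f,f)+c_0\int_D|\eta(V)|^2\quad,
\]
where $c_0>0$ and $\eta(V)$ is the trace free part of the first variation of the induced metric. The map $\sigma\mapsto\eta(du(\sigma))$ is the Cauchy-Riemann operator on fields tangent to $\p D$. It is onto, with kernel $\mathfrak m$. So $V\mapsto(f,\eta(V))$ is onto with kernel $du(\mathfrak m)$, and the first claim follows from the non-degeneracy of $Q$.

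Let $f_1,\dots,f_n$ be the normal parts of an orthonormal basis of Euclidean translations. They solve the Jacobi equation in the interior, so $Q(f_i,\cdot)=\int_{\p D}\langle\xi_i,\cdot\rangle$ for some normal sections $\xi_i$. Since $\sum|f_i|^2=n-2$ is constant,
\[
\sum_iQ(f_i,f_i)=\sum_i\int_{\p D}\langle f_i,\nabla^\perp_\nu f_i\rangle-{\mathbb I}_{\p\Om}(f_i,f_i)=-\int_{\p D}\sum_i{\mathbb I}_{\p\Om}(f_i,f_i)<0\quad.
\]
Choose $i$ with $Q(f_i,f_i)<0$, and then $V$ with normal part $f_i$ and $\eta(V)=0$.\hfill$\Box$

\subsection{The Green function with pole on the boundary.}

For $p\in\p D$, let $z_p$ be the M\"obius coordinate sending $D$ to the upper half plane, $p$ to $0$ and $-p$ to $\infty$, normalized by $g_u=|dz_p|^2$ at $p$. Then $\iota_p:=du_p:\C\to\R^n$ is an isometry for $G(u(p))$. We have $\iota_p(1)\in\Pi$ and $\iota_p(i)\perp\Pi$. We have also $\Pi=\R\,\iota_p(1)\oplus N_p$, where $N_p$ is the normal space of $u$ at $p$. Vectors attached to $p$ are measured, and identified with covectors, by means of $G(u(p))$.

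Let $K_1,K_2,K_3$ be an $L^2-$orthonormal basis of $du(\mathfrak m)$, and let $\kappa_i$ be the load $G(K_i,\cdot)\,dvol_{g_u}$. For $\tau\in\Pi$, let $\G(\cdot,p)\tau$ be the admissible solution $v$ of
\[
Jv=\pi\,\tau\,\delta_p-\pi\sum_i\langle\tau,K_i(p)\rangle\,\kappa_i\quad,\qquad\int_D\kappa_i\cdot v=0\quad.
\]
The kernel $\G$ is symmetric on $\p D\times\p D$. With $z=z_p(x)$ we have
\be\label{green}
\G(x,p)\tau=-\tau\log|z|+H(p)\tau+O(|z|^{9/10})\,|\tau|\quad,
\ee
where $H(p)$ is a symmetric endomorphism of $\Pi$, smooth in $p$. The remainder obeys the same bound after applying $|z|\nabla$ any fixed number of times. To see this, add to $v$ a cut-off of $\tau\log|z|$. The sum has a load in $W^{-1,s}$ for every $s<\infty$, depending smoothly on $p$ in the coordinate $z_p$. It is thus H\"older continuous with any exponent less than one, and Schauder estimates on dyadic half annuli bound the derivatives. In particular $|\G|\le C(1+|\log d|)$ and $|\nabla\G|\le C/d$, where $d$ is the distance to the pole.

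The field $V$ of lemma~\ref{lm-second} differs from $\pi^{-1}\int\G(\cdot,p)\xi(p)\,dp$ by an element of $du(\mathfrak m)$, which is orthogonal to $\xi$. Therefore
\be\label{negative}
\int_{\p D}\int_{\p D}\langle\xi(x),\G(x,p)\xi(p)\rangle\,dx\,dp=\pi\,\delta^2E_u(V,V)<0\quad.
\ee

\subsection{Maximizing the interaction energy.}

There will be $k:=m+q-1$ necks. The neck $e\in\{1,\dots,k\}$ joins the centre to the leaf $j(e):=\min\{e,m\}$. For $e\ne f$ we put $n_{ef}:=2$ if $j(e)=j(f)$ and $n_{ef}:=1$ otherwise. For distinct points $p_1,\dots,p_k$ of $\p D$ and $\tau\in\Pi^k$ we define
\[
(\La\tau)_e:=2H(p_e)\tau_e+\sum_{f\ne e}n_{ef}\,\G(p_e,p_f)\tau_f\quad,\qquad
F(p,\tau):=-\langle\tau,\La\tau\rangle+\sum_e|\tau_e|^2\log|\tau_e|^2\quad.
\]
Let $\rho:=m^{-30}$ and $\ell:=\log m$. Let $\Theta$ be the maximum of $F$ on the compact set
\[
{\mathcal C}:=\Big\{(p,\tau)\ ;\ d(p_e,p_f)\ge\rho\ \mbox{ for }e\ne f,\quad\tau_e\in N_{p_e},\quad\sum_e|\tau_e|^2=1\Big\}\quad.
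\]

\begin{Prop}\label{pr-coulomb}
We have $c\,m\le\Theta\le C\,m\,\ell$. On the set ${\mathcal K}:=\{(p,\tau)\in{\mathcal C}\,;\,F\ge\Theta-m^{-3}\}$ we have $d(p_e,p_f)>2\rho$ for all $e\ne f$, and $|\tau_e|\ge m^{-4}$ for all $e$.
\end{Prop}

\noindent{\bf Proof of proposition~\ref{pr-coulomb}.}

\noindent{\bf Step 1 : The size of $\Theta$.} The upper bound follows from $|\G(p_e,p_f)|\le C\ell$ and $\sum|\tau_e|\le\sqrt k$.

For the lower bound, choose the $p_e$ independently and uniformly on $\p D$, and put $\tau_e:=\xi(p_e)$. By (\ref{negative}) the expectation of $-\sum_{e\ne f}\langle\tau_e,\G(p_e,p_f)\tau_f\rangle$ is at least $c\,k^2$. The event that two points are closer than $\rho$ has probability at most $Ck^2\rho$. Since $\G\in L^2$, it contributes $o(1)$ to this expectation. So some $\rho-$separated configuration satisfies $-\langle\tau,\La\tau\rangle\ge ck^2-C(k+\ell)$, while $\sum|\tau_e|^2\le Ck$. After normalization the second term of $F$ is at least $-\log k$. Hence $\Theta\ge cm$.

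\medskip

\noindent{\bf Step 2 : Balanced configurations.} Denote by $\perp$ the normal projection, and let
\[
U_e(x):=-\sum_{f\ne e}n_{ef}\,\big(\G(x,p_f)\tau_f\big)^\perp\qquad\mbox{for }x\in\p D\quad.
\]
The terms of $-\langle\tau,\La\tau\rangle$ which involve $e$ add up to $2\langle\tau_e,U_e(p_e)\rangle+O(|\tau_e|^2)$.

We call $(p,\tau)\in{\mathcal C}$ {\it balanced} if $L:=F(p,\tau)\ge\Theta-m^{-2}$ and if $\tau$ maximizes $F(p,\cdot)$ among the unit vectors which vanish on some given, possibly empty, set of indices. We then put $t:=\max|\tau_e|\ge k^{-1/2}$. The Lagrange multiplier of this maximization is $L+1$, so
\be\label{EL}
U_e(p_e)=L\,\tau_e+O(\ell\,t)\qquad\mbox{whenever }\tau_e\ne0\quad.
\ee
The fields $U_e$ and $U_f$ differ by at most $q+2$ terms. At distance at least $m^{-34}$ from all the poles this gives
\be\label{UeUf}
U_e-U_f=O(\ell\,t)\quad.
\ee
A point of $\p D$ is called {\it free} if it is at distance at least $\rho$ from all the $p_f$.

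\medskip

\noindent{\bf Step 3 : A mean value inequality.} Let $(p,\tau)$ be balanced, fix $e$, and put $x_f:=z_{p_e}(p_f)$. Let $r_1:=m^{-20}$, $r_2:=m^{-15}$ and $r_3:=m^{-10}$. We claim that there is a free point $x$ such that
\be\label{mean}
|U_e(x)|^2\ge|U_e(p_e)|^2+L\sum_{f\ne e}|\tau_f|^2\log_+\frac{r_1}{2|x_f|}-C\,\ell^3t^2\quad.
\ee

Trivialize the normal bundle isometrically near $p_e$, and let $\delta:=m^{-33}$. For $z\in\C$ define
\[
V(z):=V_0+\sum_{f\ne e,\ |x_f|\le r_3}n_{ef}\,\tau_f\,\log\max\{|z-x_f|,\delta\}\quad,
\]
where the constant $V_0$ is chosen so that $V(0)=U_e(p_e)$. We have $|V(z)|\le C\sqrt m\,(\ell+\log_+|z|)$. Moreover
\be\label{model}
U_e(x)=V(x)+O(m^{-4})
\ee
for every real $x$ with $|x|\le2r_2$ which is at distance at least $\delta$ from the $x_f$, $f\neq e$. Indeed, by (\ref{green}) the poles with $|x_f|\le r_3$ contribute an error $O(\sqrt m\,r_3^{9/10})$. The field of the other poles varies by $O(\sqrt m\,r_2/r_3)$.

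Consider the plane slit along $\{x\in\R\,;\,|x|\ge r_1\}$. Its harmonic measure seen from $0$, and its Green function with pole at $0$, are
\[
d\varpi=\frac{r_1\,dx}{\pi|x|\sqrt{x^2-r_1^2}}\quad,\qquad g(z)=\log\Big|\frac{r_1+\sqrt{r_1^2-z^2}}{z}\Big|\quad.
\]
We have $\log_+(r_1/|z|)\le g\le C+\log_+(r_1/|z|)$, and $g\le Cr_1/|z|$ for $|z|\ge r_1$. Let $\nu_f$ be the uniform probability measure on the circle $\{|z-x_f|=\delta\}$. Then $\Delta|V|^2\ge2V\cdot\Delta V=4\pi\sum n_{ef}\,(V\cdot\tau_f)\,\nu_f$, and Green's formula gives
\be\label{riesz}
\int|V|^2\,d\varpi\ge|V(0)|^2+2\sum_{f\ne e,\ |x_f|\le r_3}n_{ef}\int g\ V\cdot\tau_f\ d\nu_f\quad.
\ee
The indices with $|x_f|>r_2$ contribute $O(m^{-3})$, since $g\le Cm^{-5}$ on their circles. Let $|x_f|\le r_2$ and $\tau_f\ne0$. Moving a point by $2\delta$ near $x_f$ changes the field of the other poles by $O(\sqrt m\,\delta/\rho)$. So (\ref{model}), (\ref{UeUf}) and (\ref{EL}) give $V=L\tau_f+O(\ell t)$ on the support of $\nu_f$. There we thus have
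\[
V\cdot\tau_f\ge\frac L2|\tau_f|^2-C\,\frac{\ell^2t^2}{L}\quad,\qquad\log_+\frac{r_1}{2|x_f|}\le g\le C\ell\quad.
\]
Since $k\le CL$, the right hand side of (\ref{riesz}) is at least that of (\ref{mean}).

On the left hand side, the points which are not free have $\varpi-$measure at most $Ck\sqrt{\rho/r_1}\le Cm^{-4}$. Together with the region $|x|>r_2$, they contribute $O(m^{-2})$ to the integral. On the remaining set $|V|^2=|U_e|^2+O(m^{-3})$ by (\ref{model}). All these errors are smaller than $t^2$, and (\ref{mean}) follows.

\medskip

\noindent{\bf Step 4 : In a balanced configuration $|\tau_f|\ge t/4$ for all $f$.} Assume $|\tau_f|<t/4$, and take $e$ with $|\tau_e|=t$. By (\ref{EL}), (\ref{mean}) and (\ref{UeUf}) there is a free point $x$ with $|U_f(x)|\ge(1-o(1))Lt$. Replace $(p_f,\tau_f)$ by $(x,\tau_f')$, where $\tau_f'$ has norm $t/2$ and the direction of $U_f(x)$.

Extend $F$ to all vectors $\tau$ by the same formula, and consider
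\[
F(p,\tau)-|\tau|^2\big(L+\log|\tau|^2\big)=|\tau|^2\,\big[F(p,\tau/|\tau|)-L\big]\quad.
\]
This quantity vanishes before the replacement. By (\ref{EL}), after the replacement it is at least
\[
(1-o(1))\,Lt^2-\frac{Lt^2}{4}-L|\tau_f|^2-C\ell t^2\ge\frac{Lt^2}{2}\ge c\quad.
\]
The new vector has $|\tau|^2\le2$. After normalization we obtain a point of ${\mathcal C}$ where $F\ge L+c/2>\Theta$, which is impossible.

\medskip

\noindent{\bf Step 5 : In a balanced configuration $d(p_e,p_f)>2\rho$.} Otherwise, by step 4 and (\ref{mean}), some free point $x$ satisfies $|U_e(x)|^2\ge|U_e(p_e)|^2+c\,L\,t^2\ell$. Since $|U_e(p_e)|\le2Lt$, this gives $|U_e(x)|\ge|U_e(p_e)|+c\,t\,\ell$. Move $p_e$ to $x$ and turn $\tau_e$ in the direction of $U_e(x)$, keeping its norm. Then $F$ increases by at least $c\,t^2\ell-Ct^2>m^{-2}$, which is again impossible.

\medskip

\noindent{\bf Step 6 : Conclusion.} Let $(p,\tau)\in{\mathcal K}$. Maximizing $F(p,\cdot)$ gives a balanced configuration with the same points, so step 5 applies. Assume now $|\tau_e|<m^{-4}$. Setting $\tau_e=0$ and normalizing changes $F$ by $O(m^{-4}\sqrt m\,\ell)$, which is less than $m^{-3}$. Maximizing among the unit vectors with $\tau_e=0$ then gives a balanced configuration which contradicts step 4.\hfill$\Box$

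\section{The finite dimensional reduction.}

We put
\[
\ep:=e^{-\Theta/2}\le e^{-cm}\qquad\mbox{and}\qquad r:=\ep^{3/4}\quad.
\]
The symbol $\Os(a)$ stands for a quantity bounded by $m^Ca$. Thus $\log\ep=\Os(1)$, and $\Os(\ep^\alpha)\to0$ for every $\alpha>0$. We fix a smooth function $\vartheta$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{The glued surfaces and the Lagrangian.}

Let ${\mathcal P}$ be the open set of parameters $(p_e,b_e,\la_e,\tau_e)_{e\le k}\in(\p D\times\R\times\R\times\Pi)^k$ such that
\[
d(p_e,p_f)>\rho\quad,\qquad|b_e|,\,|\tau_e|<m^{10}\ep\quad,\qquad m^{-10}\ep^2<\la_e<m^{10}\ep^2\quad.
\]
Let $D_0$ (the centre) and $D_1,\dots,D_m$ (the leaves) be copies of $D$. For a given neck $e$ we use the coordinate $z:=z_{p_e}$ on $D_0$, and the coordinate $\zeta:=z_{p_e}-b_e$ on $D_{j(e)}$. The point $\zeta=0$ is called $p_e'$. We drop the index $e$ when it is clear, and we write $T_e:=\iota_{p_e}(1)$.

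Remove the half discs $\{|z|\le8\la/\rho\}$ and $\{|\zeta|\le8\la/\rho\}$. Identify what remains of $\{|z|<\rho/8\}$ and of $\{|\zeta|<\rho/8\}$ by
\[
\zeta\,\bar z=\la\quad.
\]
Reversing the orientation of the leaves, we obtain a connected Riemann surface $\Sigma$ with boundary. The centre and the last leaf form a double of $D$ along $q$ boundary intervals, and each other leaf is a disc attached along one interval. Hence $\Sigma$ has genus zero and $q$ boundary components. We call $\{|z|\le2r,\ |\zeta|\le2r\}$ the {\it neck} $e$.

We equip $\Sigma$ with a conformal metric $\hat g$. It is equal to $|dz|^2/|z|^2=|d\zeta|^2/|\zeta|^2$ on the identified half annuli. Elsewhere it is comparable to $g_u$, together with its derivatives, up to powers of $m$. Maps are measured in $C^{2,1/2}(\Sigma,\hat g)$, and loads in $C^{0,1/2}(\Sigma,\hat g)\times C^{1,1/2}(\p\Sigma,\hat g)$. The area of $\hat g$ and the Schauder constants are $\Os(1)$.

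On the neck $e$ let $\chi_e:=\vartheta(|z|/\ep)$, so that $d\chi_e$ is a $1-$form on $\Sigma$ supported in that neck. On each sheet $D_v$ let $\beta_v$ be a standard cut-off function, depending only on $p$. It vanishes where $|z_{p_e}|\le3r$ for some neck $e$ attached to $D_v$, and equals $1$ where $|z_{p_e}|\ge4r$ for all of them.

Our unknowns are an admissible map $X$ on $\Sigma$, {\it jumps} $h_e\in\Pi$, and multipliers $\mu_v\in\R^3$. With $\omega:=dX-\sum_eh_e\,d\chi_e$, we consider
\be\label{lagr}
{\mathcal L}(X,h,\mu):=\frac12\int_\Sigma|\omega|^2_{G(X)}-\pi\sum_e\langle\tau_e,h_e\rangle-\sum_{v,i}\mu_{v,i}\int_{D_v}\beta_v\,\kappa_i\cdot(X-u)\quad.
\ee
The equation $d{\mathcal L}=0$ has three parts.
\begin{itemize}
\item The load of $\frac12\int|\omega|^2_{G(X)}$ with respect to $X$ equals $\sum_v\beta_v\,\mu_v\cdot\kappa$.
\item The flux $\int G(X)(\omega,d\chi_e)$, restricted to $\Pi$, equals $-\pi\tau_e$.
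\item The last integrals in (\ref{lagr}) vanish.
\end{itemize}
The role of the jumps is to decouple the sheets in the linearized problem.

\subsection{The approximate solution.}

On the centre and on the leaves let
\[
v_0:=-\sum_e\G(\cdot,p_e)\tau_e\quad,\qquad v_j:=\sum_{e\,;\,j(e)=j}\G(\cdot,p_e')\tau_e\quad.
\]
Away from the poles $Jv_v=\mu_v^0\cdot\kappa$, with $\mu^0=\Os(\ep)$. Near the neck $e$, with $j=j(e)$, the expansion (\ref{green}) reads
\[
v_0=\tau_e\log|z|+c_e+\Os(\ep|z|^{9/10})\quad,\qquad v_j=-\tau_e\log|\zeta|+c_e'+\Os(\ep|\zeta|^{9/10})\quad,
\]
where $c_e,c'_e\in\Pi$ and $c_e'-c_e=(\La\tau)_e+\Os(\ep^2)$. We define the model neck and its jump by
\[
Y:=u(p_e)+c_e+\iota_{p_e}\Big(z+\frac{\la_e}{\bar z}\Big)+\tau_e\log|z|\quad,\qquad h_e^0:=b_eT_e+(\La\tau)_e-\tau_e\log\la_e\quad.
\]
The map $Y$ is admissible and harmonic. For the constant metric $G(u(p_e))$ its normal derivative along the real axis is orthogonal to $\Pi$. On $\{r\le|z|\le2r\}$ and on $\{r\le|\zeta|\le2r\}$ respectively we have
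\be\label{match}
u+v_0-Y=-\iota_{p_e}(\la_e/\bar z)+\Os(r^2)\quad,\qquad u+v_j-Y-h_e^0=-\iota_{p_e}(\la_e/\bar\zeta)+\Os(r^2)\quad,
\ee
and both expressions are $\Os(\ep^{5/4})$. We set $X^0:=u+v_v$ outside the necks, and on the neck $e$
\[
X^0:=Y+\chi_eh_e^0+\big(1-\vartheta(|z|/r)\big)(u+v_0-Y)+\big(1-\vartheta(|\zeta|/r)\big)(u+v_j-Y-h_e^0)\quad.
\]
Finally let
\be\label{W}
W:=\frac\pi2\Big[-\langle\tau,\La\tau\rangle+\sum_e\Big(|\tau_e|^2\log\la_e-4\la_e-2b_e\langle\tau_e,T_e\rangle\Big)\Big]\quad.
\ee

\begin{Lm}\label{lm-approx}{\bf[Accuracy of the Approximation]}
At $(X^0,h^0,\mu^0)$ we have
\[
\|d{\mathcal L}\|=\Os(\ep^{5/4})\qquad\mbox{and}\qquad{\mathcal L}=(m+1)A+W+\Os(\ep^{9/4})\quad.
\]
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-approx}.} Outside the necks the load of $u+v_v$ is $Jv_v+\Os(\ep^2)$. The cut-offs $\beta_v$ produce errors $\Os(\ep r^2)$, both in the load and in the constraints.

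On the neck $e$ we have $G(X^0)=G(u(p_e))+\Os(r)$, and $dX^0$ and $\omega^0$ are $\Os(r)$. The form $\omega^0$ is equal to $dY$ except on the two interpolation regions, where the difference is $\Os(\ep^{5/4})$. So the load is $\Os(r^2+\ep^{5/4})$. The flux is $-\pi\tau_e+\Os(\ep^2)$: the term $\iota_{p_e}(z+\la/\bar z)$ does not contribute to it, because $\int_0^\pi\iota_{p_e}(e^{i\theta})\,d\theta$ is orthogonal to $\Pi$. This proves the first estimate.

For the second one, put $R:=2r$ and observe that $r^3=\ep^{9/4}$. On the complement of the necks we expand $E(u+v_v)$ to second order and integrate by parts. The term of order zero is $(m+1)A-k\pi R^2+\Os(r^3)$. The term of order one is an integral over the half circles of radius $R$. Its leading part vanishes by the same orthogonality, and the rest is $\Os(\ep r^{19/10})$. The term of order two is
\[
-\frac\pi2\sum_e\langle\tau_e,\,2\tau_e\log R+c_e-c_e'\rangle+\Os(\ep^2r^{9/10})\quad.
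\]
On each neck we can replace $G$ by $G(u(p_e))$ with an error $\Os(r^3)$. The three non-constant terms of $Y$ are mutually orthogonal for the Dirichlet integral. So the energy of $Y$ is
\[
\pi R^2+\frac\pi2\,|\tau_e|^2\log\frac{R^2}{\la_e}+\Os(\ep^{5/2})\quad.
\]
Let $Z$ be one of the two interpolation terms. Its own energy is $\Os(\ep^{5/2})$. Since $Y$ is harmonic, the cross term $\int\nabla Y\cdot\nabla Z$ is the integral of $\p_\nu Y\cdot Z$ over the end of the neck. By (\ref{match}) this equals $-\pi\la_e+\Os(\ep^{9/4})$.

Adding up, we obtain
\[
\frac12\int_\Sigma|\omega^0|^2=(m+1)A+\frac\pi2\langle\tau,\La\tau\rangle-\sum_e\Big(\frac\pi2|\tau_e|^2\log\la_e+2\pi\la_e\Big)+\Os(\ep^{9/4})\quad.
\]
Subtracting $\pi\sum\langle\tau_e,h^0_e\rangle$ gives (\ref{W}). The last term of (\ref{lagr}) is $\Os(\ep^2r^2)$.\hfill$\Box$

\subsection{The linearized problem.}

\begin{Lm}\label{lm-linear}{\bf[Invertibility]}
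The linearization of the system $d{\mathcal L}=0$ at $(X^0,h^0,\mu^0)$ is invertible, and its inverse has norm $\Os(1)$.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-linear}.} The linearization is a compact perturbation of a Laplacian with Neumann and Dirichlet conditions. It is therefore Fredholm of index zero, and it suffices to construct a right inverse of norm $\Os(1)$ up to an error $\Os(\ep^{1/4})$.

Let a load $f$, fluxes $\theta_e\in\Pi^\ast$ and constraint values $\gamma_v\in\R^3$ be given, all of norm at most one. Let $\psi_e$ be a density of mass one and bounded norm, supported in $\{\ep<|z|<2\ep\}$. We split $f$ into loads $f_v$ on the full discs $D_v$. Outside the necks we put $f_v:=f$. On the neck $e$ we put
\[
f_0:=(1-\chi_e)f+\theta_e\psi_e\quad,\qquad f_{j(e)}:=\chi_ef-\theta_e\psi_e\quad,
\]
and we extend these loads by zero. By lemma~\ref{lm-second} we can solve on $D_v$
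\[
Jw_v=f_v+\dot\mu_v\cdot\kappa\quad,\qquad\int\kappa_i\cdot w_v=\gamma_{v,i}\quad.
\]
The Green kernel of $J$ is logarithmic and the $\hat g-$area is $\Os(1)$. Hence $\dot\mu_v$ and $\sup|w_v|$ are $\Os(1)$, and by Schauder estimates so is the norm of $w_v$. The load $f_0$ vanishes for $|z|<\ep$, and $f_j$ vanishes for $|\zeta|<\la/2\ep$. Estimates on these half discs give, in the norms of $\hat g$,
\be\label{decay}
w_0-w_0(p_e)=\Os(\ep^{1/4})\ \mbox{ on }\{r\le|\zeta|\le2r\}\quad,\qquad w_j-w_j(p_e')=\Os(\ep^{1/4})\ \mbox{ on }\{r\le|z|\le2r\}\ .
\ee
Put $\dot h_e:=w_j(p_e')-w_0(p_e)\in\Pi$. Let $w:=w_v$ outside the necks, and on the neck $e$
\[
w:=\vartheta(|\zeta|/r)\,\big(w_0-w_0(p_e)\big)+\vartheta(|z|/r)\,\big(w_j-w_j(p_e')\big)+w_0(p_e)+\chi_e\dot h_e\quad.
\]
By (\ref{decay}), on the neck $\dot\omega:=dw-\dot h_e\,d\chi_e$ is equal to $dw_0+dw_j+\Os(\ep^{1/4})$.

Outside the necks the linearized operator is $J+\Os(\ep)$. On the neck $e$, the linearized operator and the operators $J$ of the two sheets all agree up to $\Os(r)$ with the flat operator of $G(u(p_e))$, applied respectively to $\dot\omega$, $dw_0$ and $dw_j$. The loads $\kappa_i$ are $\Os(r^2)$ there. So the load equation and the constraints hold up to $\Os(\ep^{1/4})$.

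For the flux, we test the equation of $w_0$ against $\chi_e$, extended by $1$ to $\{|z|<\ep\}\subset D_0$. We test that of $w_j$ against $\chi_e-1$, extended by $-1$ around $p_e'$. Up to $\Os(\ep)$, the linearized flux is then
\[
\int\chi_e\,f_0+\int(\chi_e-1)\,f_j=\theta_e\int\psi_e=\theta_e\quad,
\]
the two terms containing $f$ being opposite. This proves the lemma.\hfill$\Box$

\subsection{The reduced energy.}

The second derivatives of the system are $\Os(1)$ near $(X^0,h^0,\mu^0)$. By lemmas~\ref{lm-approx} and \ref{lm-linear} and the contraction principle, for each point of ${\mathcal P}$ there is a locally unique solution of $d{\mathcal L}=0$ with
\be\label{close}
\|X-X^0\|+|h-h^0|+|\mu-\mu^0|=\Os(\ep^{5/4})\quad.
\ee
Nearby surfaces $\Sigma$ can be identified by diffeomorphisms, and the implicit function theorem then shows that this solution depends smoothly on the parameters. We define the smooth function ${\mathcal R}:={\mathcal L}(X,h,\mu)$ on ${\mathcal P}$. Since $(X,h,\mu)$ is critical, a derivative of ${\mathcal R}$ can be computed by differentiating ${\mathcal L}$ along any smooth family of admissible competitors through it.

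We need the variation with respect to the gluing. On the half annulus $\{\ep/4<|z|<\ep/2\}$ of the neck $e$, the map $X$ is harmonic and satisfies the free boundary condition. Its Hopf differential $\varphi\,dz^2$, where $\varphi:=G(X)(X_z,X_z)$, is thus holomorphic and real on the real axis. We extend it by reflection, and we write $\Res_e$ for $\frac1{2\pi i}\oint\,dz$ over this annulus.

Let $V=V(z)\p_z$, with $V$ a real quadratic polynomial. Let $\eta$ be a radial cut-off equal to $1$ near $|z|=\ep/4$ and to $0$ near $|z|=\ep/2$. Composing $X$ with the flow of $\eta V$ on the half annulus gives a competitor on a new surface. On that surface the gluing map ${\mathfrak g}(z)=b+\la/\bar z$ is replaced by ${\mathfrak g}\circ\exp(tV)$. The derivative of the energy is
\be\label{hopf}
4\,\mbox{Re}\int\varphi\ \p_{\bar z}(\eta V)\ dx\,dy=-2\pi\,\Res_e(\varphi V)\quad.
\ee
The derivative in $\log\la_e$ corresponds to $V=-z$, and the derivative in $b_e$ to $V=-z^2/\la_e$. These variations change neither the $\beta_v$ nor, in the coordinate $z$, the $\chi_e$. Hence
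\be\label{deriv}
\p_{\tau_e}{\mathcal R}=-\pi h_e\quad,\qquad\la_e\p_{\la_e}{\mathcal R}=2\pi\Res_e(\varphi z)\quad,\qquad\p_{b_e}{\mathcal R}=\frac{2\pi}{\la_e}\Res_e(\varphi z^2)\quad.
\ee

\begin{Lm}\label{lm-reduced}{\bf[Expansion of the Reduced Energy]}
The function ${\mathcal R}-(m+1)A-W$ is $\Os(\ep^{9/4})$. So are its derivatives by $\ep\,\p_{\tau_e}$, $\ep\,\p_{b_e}$ and $\la_e\p_{\la_e}$.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-reduced}.} By lemma~\ref{lm-approx} and (\ref{close}), the value of ${\mathcal L}$ changes by $\Os(\ep^{5/2})$ between the approximate and the exact solution. This gives the first claim. Since $\p_{\tau_e}W=-\pi h_e^0$, the derivative in $\tau_e$ is controlled by (\ref{deriv}) and (\ref{close}).

On the half annulus above, $dX=dY+\Os(\ep^{5/4})$ and $dY=\Os(\ep)$. With $\tau^T:=\langle\tau_e,T_e\rangle$, a direct computation for $Y$ then gives
\[
z^2\varphi=\frac{\tau^Tz}{2}+\Big(\frac{|\tau_e|^2}{4}-\la_e\Big)-\frac{\la_e\tau^T}{2z}+\Os(\ep^{9/4})\quad.
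\]
Inserting this in (\ref{deriv}) gives the corresponding derivatives of (\ref{W}), with the stated error.\hfill$\Box$

\begin{Lm}\label{lm-critical}{\bf[Critical Points are Minimal Surfaces]}
At a critical point of ${\mathcal R}$ we have $h=0$ and $\mu=0$. The map $X$ is then a conformal harmonic immersion satisfying the free boundary condition, and its area is ${\mathcal R}$.
\end{Lm}
\noindent{\bf Proof of lemma~\ref{lm-critical}.} By (\ref{deriv}) we have $h=0$ and
\be\label{twores}
\Res_e(\varphi z)=\Res_e(\varphi z^2)=0\quad.
\ee
In particular $X$ is harmonic on the whole of each neck. The fields $\p_\zeta$, $\zeta\p_\zeta$, $\zeta^2\p_\zeta$ correspond under the gluing to $-\la^{-1}z^2\p_z$, $-z\p_z$, $-\la\p_z$. So (\ref{twores}) gives, for a M\"obius field $V$ of the leaf with bounded coefficients,
\be\label{leaf}
\Res_e(\varphi\ {\mathfrak g}^\ast V)=O(\la_e)\,|\Res_e\varphi|\quad.
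\ee

\noindent{\bf Step 1 : The multipliers vanish.} Moving $p_e$ at unit speed changes the coordinate $z_{p_e}$ by a bounded M\"obius field $V_1$, with $|V_1(0)|=1$. It does so on both sheets, so the gluing map varies by $V_1-{\mathfrak g}^\ast V_1$. The motion of $\chi_e$, and that of the scalar product in $\langle\tau_e,h_e\rangle$, have no effect since $h=0$. The motion of the $\beta_v$ contributes $\Os(r\ep)|\mu|$, because $X-u=\Os(\ep)$ on their support. From $\p_{p_e}{\mathcal R}=0$, (\ref{hopf}), (\ref{twores}) and (\ref{leaf}) we deduce
\[
|\Res_e\varphi|=\Os(\ep^{7/4})\,|\mu|\quad.
\]
Now take the field $V\in\mathfrak m$ with $du(V)=K_i$ on a sheet $D_v$, and cut it off inside the necks attached to $D_v$. We differentiate the energy of $X$ along its flow in two ways. By the equation for $X$ the derivative is
\[
\int\beta_v\,\mu_v\cdot\kappa\cdot dX(V)=\mu_{v,i}+\Os(\ep)\,|\mu|\quad.
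\]
By (\ref{hopf}) it is a sum of residues, hence it is $\Os(1)\max_e|\Res_e\varphi|$ by (\ref{twores}) and (\ref{leaf}). Thus $|\mu|\le\Os(\ep)|\mu|$. This gives $\mu=0$, and then $\Res_e\varphi=0$ for all $e$.

\medskip

\noindent{\bf Step 2 : Conformality.} The Hopf differential is now holomorphic on $\Sigma$ and real on $\p\Sigma$. Let $M$ be its supremum norm for $\hat g$. We reflect each sheet into a Riemann sphere with small discs removed.

Around each of these discs the Laurent series $\sum c_lz^l(dz/z)^2$ has $c_{-1}=c_0=c_1=0$, and the same holds in the coordinate $\zeta$. Cauchy's estimate on $|z|=8\la/\rho$ gives $|c_{-l}|\le M(8\la/\rho)^l$. The polar part $\sum_{l\ge2}c_{-l}z^{-l}(dz/z)^2$ is holomorphic on the sphere outside the disc. Its $\hat g-$norm is $\Os(\la)M$ wherever $|z|\ge\sqrt\la$.

The sphere carries no non-zero holomorphic quadratic differential. So on each sheet the Hopf differential is the sum of its polar parts. The regions $\{|z|\ge\sqrt\la\}$ of the centre and $\{|\zeta|\ge\sqrt\la\}$ of the leaves cover $\Sigma$. Hence $M\le\Os(\ep^2)M$, and $M=0$.

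\medskip

\noindent{\bf Step 3 : No branch points.} By (\ref{close}), $dX=\omega^0+\Os(\ep^{5/4})$. In polar coordinates on a neck,
\[
|\p_\theta Y|=|z|+\frac{\la}{|z|}\ge2\sqrt\la\ge m^{-5}\ep\quad.
\]
Outside the necks, $|du|_{\hat g}\ge m^{-C}r$ and $dX-du=\Os(\ep)$. So $dX$ vanishes nowhere, and $X$, being conformal, is an immersion. Finally $\mbox{Area}(X)=E(X)={\mathcal R}$.\hfill$\Box$

\section{The proofs of the main results.}

\subsection{Proof of theorem~\ref{th-local}.}

\noindent{\bf Step 1 : Normal form of $W$.} Let $x=(p,\hat\tau)$ be a point of a neighborhood of ${\mathcal K}$ in ${\mathcal C}$, and put $s:=2e^{-F(x)/2}$. On ${\mathcal K}$ we have $2\ep\le s\le3\ep$. We introduce small real variables $y=(\sigma,(\alpha_e,\xi_e,\beta_e)_{e\le k})$ by
\[
\tau_e=\tau_e^\perp+\tau_e^\top\quad,\qquad\tau_e^\perp:=s\,e^\sigma\hat\tau_e\quad,\qquad\tau_e^\top:=s\,\xi_eT_e\quad,\qquad\la_e:=\frac14\,|\tau_e^\perp|^2\,e^{\alpha_e}\quad,
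\]
and
\[
s\,\beta_e:=b_e+\Big\langle T_e,\big(\La(\tau^\perp+\tfrac12\tau^\top)\big)_e\Big\rangle-\frac12\,s\,\xi_e\log\la_e\quad.
\]
By proposition~\ref{pr-coulomb}, for $x\in{\mathcal K}$ and $|y|\le1$ these parameters belong to ${\mathcal P}$, and $(x,y)$ are local coordinates there. The $y-$derivatives of $\tau/\ep$, $b/\ep$ and $\log\la$ are $\Os(1)$. Substituting in (\ref{W}) gives
\[
W=\frac{\pi s^2}{2}\Big[e^{2\sigma}\Big(2\sigma-1-\sum_e|\hat\tau_e|^2(e^{\alpha_e}-1-\alpha_e)\Big)-2\sum_e\xi_e\beta_e\Big]\quad.
\]
Let $y_+:=(\sigma,(\xi-\beta)/\sqrt2)$ and $y_-:=(\alpha,(\xi+\beta)/\sqrt2)$. The bracket is $-1+q_+(y_+)-q_-(y_-)+O(|y|^3)$. Here $q_\pm$ are quadratic forms whose eigenvalues lie in $[m^{-8}/2,\,2]$, since $|\hat\tau_e|\ge m^{-4}$.

Let $\eta:=\ep^{1/8}$, and consider the compact block
\[
{\mathcal B}:=\{x\in{\mathcal K}\ ,\ |y_+|\le\eta\ ,\ |y_-|\le\eta\}\quad.
\]
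By lemma~\ref{lm-reduced} we have on ${\mathcal B}$
\be\label{value}
{\mathcal R}=(m+1)A-2\pi\,e^{-F(x)}\,\big(1+\Os(\ep^{1/4})\big)\quad.
\ee
Moreover the vector field $Z_1:=y_+\cdot\p_{y_+}-y_-\cdot\p_{y_-}$ satisfies
\be\label{Z1}
Z_1{\mathcal R}\ge c\,m^{-8}\ep^2|y|^2-\Os(\ep^{9/4})\,|y|>0\qquad\mbox{where }|y|\ge\eta/2\quad.
\ee

\noindent{\bf Step 2 : Existence of a critical point.} Assume that ${\mathcal R}$ has no critical point in ${\mathcal B}$. By (\ref{Z1}) we can patch $Z_1$ with a gradient of ${\mathcal R}$. This gives a smooth vector field $Z$, defined near ${\mathcal B}$, such that $Z{\mathcal R}>0$ on ${\mathcal B}$ and $Z=Z_1$ where $|y|\ge3\eta/4$.

Let $x_0$ be a point where $F=\Theta$. Follow the trajectories of $Z$ starting from the ball $B:=\{x=x_0,\ y_-=0,\ |y_+|\le\eta\}$. Since ${\mathcal R}$ increases along them, (\ref{value}) gives $F(x)\ge\Theta-\Os(\ep^{1/4})>\Theta-m^{-3}$. By proposition~\ref{pr-coulomb} the boundary of ${\mathcal K}$ is contained in $\{F=\Theta-m^{-3}\}$, so it is never reached. The face $|y_-|=\eta$ is not reached either, since $Z$ points inwards there.

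By compactness $Z{\mathcal R}$ has a positive lower bound on ${\mathcal B}$. So every trajectory leaves ${\mathcal B}$ in finite time, and it does so transversally through the face $|y_+|=\eta$. The coordinate $y_+$ of the exit point depends continuously on the initial point. It defines a retraction of $B$ onto $\p B$, which is impossible. Hence ${\mathcal R}$ has a critical point in ${\mathcal B}$.

\medskip

\noindent{\bf Step 3 : Properties of the surface.} Let $X_m$ be the immersion given by lemma~\ref{lm-critical} at this critical point. In the original Euclidean coordinates it is harmonic, with boundary values in $\p\Om$. By convexity and the maximum principle its interior lies in $\Om$. The bounds (\ref{area}) follow from (\ref{value}) and from $cm\le\Theta\le Cm\log m$.

Outside the necks, each of the $m+1$ sheets is $\Os(\ep/r)-$close to $u$ in $C^1(g_u)$. The necks have total area $\Os(r^2)$ and lie within $\Os(r)$ of $u(D)$. This gives the Hausdorff and varifold convergences.

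In ${\mathcal B}$ we have $\la_e=\frac14|\tau_e|^2(1+o(1))$ and $|\tau_e^\top|=o(|\tau_e|)$, uniformly in $e$. Fix a large constant $C_0$. After translation and rescaling by $|\tau_e|^{-1}$, the restriction of $X_m$ to
\[
\Sigma_e:=\{C_0^{-1}\sqrt{\la_e}\le|z|\le C_0\sqrt{\la_e}\}
\]
is therefore $C^1-$close to a compact piece of a half-catenoid. In particular $X_m$ is injective on $\Sigma_e$. At a point $x$ of the waist $\{|z|=\sqrt{\la_e}\}$, the tangent plane contains a direction almost normal to $u(D)$. So the image of $X_m$ is not $u(D)$.

Outside $\bigcup_f\Sigma_f$ the tangent planes make a small angle with those of $u(D)$ at nearby points. The sets $X_m(\Sigma_f)$ lie within $\Os(\ep)$ of the points $u(p_f)$, which are $c\rho-$separated. Hence no other point of $\Sigma$ has the same image and the same tangent plane as $x$. Thus $X_m$ does not factor through a non-trivial covering. This concludes the proof of theorem~\ref{th-local}.\hfill$\Box$

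\subsection{Proof of theorem~\ref{th-main}.}

Let ${\mathcal U}$ be the set of convex bodies of $\R^3$ which contain a non-degenerate embedded free boundary minimal disc. By the implicit function theorem ${\mathcal U}$ is open. If $\Om\in{\mathcal U}$, the images of the surfaces $X_m$ of theorem~\ref{th-local} converge to $u(D)$ and are different from it. So infinitely many of them are distinct.

It remains to prove that ${\mathcal U}$ is dense. By the theorem of Gr\"uter and Jost \cite{GJ} (see also \cite{HK}), every convex body $\Om\subset\R^3$ contains an embedded free boundary minimal disc $u$. Let $\phi$ be a smooth function on $\p\Om$ equal to $\frac12\mbox{dist}(\cdot,u(\p D))^2$ near $u(\p D)$. Let $\Om_\delta$ be the domain bounded by the inner normal graph of $\delta\phi$.

For small $\delta$ this is a convex body in which $u$ is still a free boundary minimal disc. Its second variation becomes
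\[
Q_\delta(f,f)=Q(f,f)-\delta\int_{\p D}f^2\quad.
\]
The associated boundary value problems form a holomorphic Fredholm family of index zero in $\delta\in\C$. If $\delta$ is not real, an element of the kernel vanishes on $\p D$, as one sees by taking the imaginary part of $Q_\delta(f,\bar f)$. Its normal derivative then vanishes too, so it is zero by unique continuation. Hence $Q_\delta$ is degenerate only for a discrete set of $\delta$, and $\Om_\delta\in{\mathcal U}$ for all small $\delta\ne0$.\hfill$\Box$

\subsection{Proof of corollary~\ref{co-ell}.}

Consider the flat disc $\{x_1=0\}$, and put $w:=(x_2^2/a_2^4+x_3^2/a_3^4)^{-1/2}$ on its boundary. Its second variation is $\int|\nabla f|^2-a_1^{-2}\int_\p w\,f^2$. We have to check that $a_1^{-2}$ is not an eigenvalue of the problem
\[
\Delta f=0\quad,\qquad\p_\nu f=\mu\,w\,f\quad.
\]
For $j=2,3$ the coordinate $x_j$ is an eigenfunction, with $\mu=a_j^{-2}$. It is positive on a half ellipse, so it has the lowest eigenvalue among functions which are odd in $x_j$.

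An eigenfunction for the first positive eigenvalue can be chosen even or odd in each variable, and it has two nodal domains. If it were even in both variables, each nodal domain would be invariant under $x\mapsto-x$. Each would then contain a closed curve symmetric with respect to the origin. By the maximum principle both would contain the origin, which is absurd. So the first positive eigenvalue is $a_2^{-2}>a_1^{-2}$, and the disc is non-degenerate.

Theorem~\ref{th-local} applies with $q=1$. The resulting discs contain catenoidal pieces, so they are not planar.\hfill$\Box$

\end{document}
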